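\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{notation}{Notation}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}

\begin{document}

\title{On Huygens operators with first-order terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A wave operator with lower-order terms is called a Huygens operator if its fundamental solutions are supported on light cones. We determine, in every dimension, the analytic static magnetic fields compatible with this property. They are the sums of Dirac monopoles in mutually orthogonal three-dimensional subspaces of $\R^n$, $n$ odd, with integer strengths satisfying $\sum|q_j|\le(n-3)/2$. We also construct real Huygens operators, depending on arbitrary functions, whose first-order terms cannot be removed. They disprove Berest's modified Hadamard conjecture in every even space-time dimension $d\ge6$.
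\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A flash of light in three-dimensional space is seen for an instant and leaves no afterglow. Hadamard \cite{Had} asked which hyperbolic equations of second order share this property. On Minkowski space $\R^d$, with constant metric $(g_{ij})$ and wave operator $\Box$, the question concerns the operators
\begin{equation}\label{eq:P}
P=\sum_{i,j}g^{ij}(\partial_i+A_i)(\partial_j+A_j)-u .
\end{equation}

\begin{definition}[cf.\ \cite{Gun}]
We call $P$ a \emph{Huygens operator} if, near every point $y$, its forward and backward fundamental solutions with pole $y$ are supported on the light cone of $y$. Two operators are \emph{equivalent} if they differ by a conformal change of variables and by multiplication, on either side, by non-vanishing functions. The \emph{field} of $P$ is the $2$-form $F=dA$.
\end{definition}

Equivalence preserves the field, and the first-order terms can be removed locally exactly when $F=0$. Hadamard showed that $d$ must be even and at least four. The lowest case has been understood since 1939.

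\begin{theorem}[Mathisson \cite{Mat}]
Every Huygens operator \eqref{eq:P} with real coefficients in dimension $d=4$ is locally equivalent to $\Box$.
\end{theorem}

This fails for $d\ge6$, as Stellmacher \cite{Ste} discovered. Further examples are due to Lagnese and Stellmacher \cite{LS}, Berest and Veselov \cite{BV94}, and Berest and Lutsenko \cite{BL}. Chalykh, Feigin and Veselov \cite{CFV} unified them by means of locus configurations of hyperplanes. All these examples have $F=0$. Berest proposed a single mechanism to account for every Huygens operator on Minkowski space.

\begin{definition}[\cite{Ber}]
Put $\operatorname{ad}(T)=PT-T\Box$. The operator $P$ is \emph{$M$-gauge related} to $\Box$ if $\operatorname{ad}^M(\vartheta)=0$ for some non-vanishing function $\vartheta$.
\end{definition}

\begin{conjecture}[Modified Hadamard conjecture \cite{Ber}; see also \cite{BL}]
Every Huygens operator \eqref{eq:P} is $M$-gauge related to $\Box$ for some $M$.
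\end{conjecture}

The results on first-order terms known to us concern four dimensions and conclude that $F=0$; see, for instance, \cite{AMS} for curved metrics. We know of no earlier scalar Huygens operator with a non-zero real or purely imaginary field.

Our method comes from geometric tomography. Yaskin and Zawalski \cite{YZ} classified the smooth symmetric convex bodies whose volume function is \emph{separable}, that is, a finite sum of products of functions of one variable each. In their proof, separability confines an infinite sequence of derivatives to a finite-dimensional space. This makes the unknown function algebraic, and valuations then determine it. We apply this scheme to Hadamard's coefficients, which turn out to be separable along every line.

\section{Statement of the results}

We start with the examples.

\begin{definition}
Let $\ell(\tau,x)=\alpha(\tau)\cdot x-c(\tau)$ be a smooth family of affine functions. Suppose that a smooth function $\tau(x)$ satisfies $\ell(\tau(x),x)=0$ and $R(x):=\partial_\tau\ell(\tau(x),x)\ne0$. We associate with it the $1$-form
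\[
a=\frac{\alpha'(\tau(x))\cdot dx}{R(x)} .
\]
The family is \emph{null} if $\alpha\cdot\alpha\equiv0$ and $\alpha\neq0$. In that case we put
\[
P_m=\Box+\frac{2m}{R}\,\alpha'(\tau(x))\cdot\nabla .
\]
The same definitions apply in any signature, and to holomorphic families with complex $\tau(x)$.
\end{definition}

\begin{theorem}\label{thm:ex}
Let $m\ge1$ be an integer and let $d\ge2m+4$ be even. For every real null family in Minkowski space $\R^d$, the real operator $P_m$ is a Huygens operator. Its field is non-zero wherever $\alpha'$ is not parallel to $\alpha$.

If $\alpha=(1,\cos\tau,\sin\tau,0,\dots,0)$ and $c=0$, then no operator equivalent to $P_m$ is $M$-gauge related to $\Box$. Thus the modified Hadamard conjecture fails for every even $d\ge6$.
\end{theorem}

In Euclidean space, null families are necessarily complex, and the simplest one with $da\ne0$ produces a familiar field.

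\begin{definition}
Let $E\subset\R^n$ be a three-dimensional linear subspace. Let $x_1,x_2,x_3$ be orthonormal coordinates of the projection of $x-x_*$ onto $E$, for some $x_*\in\R^n$. The \emph{unit monopole in $E$} is the $2$-form
\[
\mathsf M=\frac{x_1\,dx_2\wedge dx_3+x_2\,dx_3\wedge dx_1+x_3\,dx_1\wedge dx_2}{\varrho^3},\qquad \varrho^2=x_1^2+x_2^2+x_3^2 .
\]
\end{definition}

The main theorem says that monopoles account for all static magnetic fields that obey Huygens' principle.

\begin{theorem}\label{thm:main}
Let $A$ be a purely imaginary, real-analytic $1$-form on a convex domain $\Omega\subset\R^n$, and write $dA=iB$. The following are equivalent.
\begin{enumerate}
\item For some real-analytic $u:\Omega\to\R$, the operator $-\partial_0^2+\sum_{j=1}^n(\partial_j+A_j)^2-u$ is a Huygens operator on $\R\times\Omega$.
\item The dimension $n\ge3$ is odd, and $B=q_1\mathsf M_1+\dots+q_s\mathsf M_s$ with $s\ge0$. Here the $\mathsf M_j$ are unit monopoles in mutually orthogonal subspaces, and the $q_j$ are integers with
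\[
|q_1|+\dots+|q_s|\le\frac{n-3}2 .
\]
\end{enumerate}
If \textup{(2)} holds, one may take $u=\sum_jq_j^2/\varrho_j^2$.
\end{theorem}

The hypothesis is local: no decay, symmetry or rationality is assumed. Dirac's quantization rule allows $q\in\frac12\mathbb Z$, so Huygens' principle retains every second charge. The pairing of a monopole with the potential $q^2/\varrho^2$ is known from Zwanziger's work \cite{Zwa}.

The theorem classifies the fields. It does not list all the potentials $u$ that may accompany them, and it leaves the time-dependent case open.

\begin{question}
Which real $2$-forms on Minkowski space are fields of Huygens operators?
\end{question}

\section{Definitions and basic concepts}

\begin{notation}
The dot product is bilinear, also on complex vectors. We write $F_{ij}=\partial_iA_j-\partial_jA_i$. For a meromorphic germ $f$ at a real point, $\bar f$ is the meromorphic germ that takes the conjugate values at real points.
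\end{notation}

\subsection{Hadamard coefficients}

Let $L$ be an operator of the form \eqref{eq:P} in $n$ variables, of any signature. Its \emph{Hadamard coefficients} are the unique functions $U_k(x,y)$, smooth near the diagonal, such that
\begin{equation}\label{eq:transport}
\bigl(k+(x-y)\cdot(\nabla_x+A(x))\bigr)U_k=L_xU_{k-1},\qquad U_{-1}=0,\quad U_0(y,y)=1 .
\end{equation}
The recursion says that $H_0\sum_kU_kt^k$ formally solves $\partial_tH=LH$, where $H_0=(4\pi t)^{-n/2}e^{-(x-y)\cdot(x-y)/4t}$.

\begin{theorem}[Hadamard's criterion \cite{Had,Gun}]\label{thm:crit}
An operator \eqref{eq:P} on Minkowski space is a Huygens operator if and only if $d=2p+2\ge4$ and $U_p(x,y)=0$ whenever $x-y$ is null.
\end{theorem}

Replacing $A$ by $A+d\chi$ multiplies each $U_k$ by $e^{\chi(y)-\chi(x)}$. We have $U_0=\exp(-\int_y^xA)$, with the integral taken along the segment. Differentiating, and writing $y_s=y+s(x-y)$, we get
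\begin{align}
W_i:=\partial_{y_i}\log U_0&=A_i(y)-\int_0^1(1-s)\sum_jF_{ij}(y_s)(x_j-y_j)\,ds,\label{eq:W}\\
A^y_i:=A_i(x)+\partial_{x_i}\log U_0&=-\int_0^1s\sum_jF_{ij}(y_s)(x_j-y_j)\,ds.\label{eq:radial}
\end{align}
The quotients $U_k/U_0$ satisfy \eqref{eq:transport} with $A^y$ in place of $A$. Hence $U_k(x,x)$ is a polynomial in the derivatives of $u$ and $F$. It equals $(-u)^k/k!$ plus terms of degree less than $k$ in $u$ and its derivatives.

\begin{lemma}\label{lem:comp}
Let the signature be Euclidean, $A$ imaginary and $u$ real. Then $U_k(y,x)=\overline{U_k(x,y)}$. Moreover, for $0<\theta<1$,
\[
U_k(x,x')=\sum_{i+j+l=k}\frac{\theta^{i+j}(1-\theta)^{i+l}}{i!}\,\Delta_y^i\bigl[U_j(x,y)U_l(y,x')\bigr]\Big|_{y=(1-\theta)x+\theta x'} .
\]
\end{lemma}

\begin{proof}
Cut off the coefficients away from the segment. The heat kernel $H$ of the resulting self-adjoint operator is Hermitian. By the Feynman--Kac--It\^o formula (see \cite{Sim}), $|H|\le e^{Ct}H_0$, and $H/H_0\sim\sum U_kt^k$ locally uniformly as $t\to0$. Now apply Laplace's method to $H(x,x',t)=\int H(x,y,\theta t)H(y,x',(1-\theta)t)\,dy$.
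\end{proof}

\subsection{Valued fields}

A valuation on a field extends to every larger field \cite[Theorem~3.1.2]{EP}. If it is trivial on a subfield $k$, then non-zero elements with distinct valuations are linearly independent over $k$. So, as observed in \cite{YZ}, it takes only finitely many values on a finite-dimensional $k$-subspace.

\subsection{Algebraic functions}

We use three classical facts.
\begin{itemize}
\item[(A)] An analytic function that is algebraic in each variable separately is algebraic \cite[Chapter~IX]{BM}.
\item[(B)] If a line $\Lambda$ is transversal to a reduced hypersurface $S\subset\PP^n$, then $\pi_1(\Lambda\setminus S)\to\pi_1(\PP^n\setminus S)$ is onto \cite[Chapter~4]{Dim}.
\item[(C)] The monodromy group of a generic hyperplane section of an irreducible complex projective curve is the full symmetric group \cite[Chapter~III, \S1]{ACGH}.
\end{itemize}
For a reducible curve, the group in (C) is the product of the symmetric groups of the components. Indeed, by biduality, a generic hyperplane tangent to a non-linear component is transversal to the others. It therefore gives a transposition in that factor alone.

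\section{Proofs of the theorems}

We first compute the Hadamard coefficients of the examples. Intertwining operators have been used in this subject since \cite{LS}. For the monopole, the operator $D$ below is essentially the spin-raising operator of \cite{NP}.

\begin{proposition}\label{prop:ex}
For a null family in any signature, the Hadamard coefficients of $P_m$ vanish for $k>m$.
\end{proposition}

\begin{proof}
We have $\nabla\tau=-\alpha/R$ and $\alpha\cdot\alpha'=0$. Put $D=\alpha(\tau(x))\cdot\nabla$ and $D'=\alpha'(\tau(x))\cdot\nabla$. Then
\[
D\tau=D'\tau=DR=0,\qquad [D,D']=0,\qquad \nabla\tau\cdot\nabla\tau=\Box\tau=0 .
\]
It follows that $\Box D=D\Box-2R^{-1}D'D$. Hence $P_mD=DP_{m-1}$, and so $P_mD^m=D^m\Box$.

Fix $y$ and put
\[
Q_1=\alpha(\tau(x))\cdot(x-y),\qquad Q_2=\alpha(\tau(y))\cdot(x-y),\qquad \kappa=\alpha(\tau(x))\cdot\alpha(\tau(y)).
\]
Since $\alpha(\tau(y))$ is null, $(t/Q_2)^mH_0$ solves $\partial_tH=\Box H$ where $Q_2\ne0$. Applying $(-2D)^m$ gives a solution of $\partial_tH=P_mH$. As $DQ_1=D\kappa=0$ and $DQ_2=\kappa$, this solution is $H_0\sum_{k=0}^mU_kt^k$ with
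\[
U_k=2^k\binom mk\frac{(m+k-1)!}{(m-1)!}\Bigl(\frac{Q_1}{Q_2}\Bigr)^{m-k}\Bigl(\frac{\kappa}{Q_2^2}\Bigr)^k .
\]
Both $Q_1=-\ell(\tau(x),y)$ and $Q_2=\ell(\tau(y),x)$ equal $\tau(y)-\tau(x)$ times a smooth function whose value on the diagonal is $R$. Also, $-2\kappa$ is the scalar square of $\alpha(\tau(x))-\alpha(\tau(y))$. So the $U_k$ are smooth near the diagonal and $U_0(y,y)=1$. They are therefore the Hadamard coefficients.
\end{proof}

The operator $P_m$ has the form \eqref{eq:P} with $A=ma$. Since $\alpha\cdot\alpha''=-\alpha'\cdot\alpha'$, the form $a$ has zero divergence, so $u=m^2\alpha'\cdot\alpha'/R^2$. With $R'=\partial_\tau^2\ell$ we have $a=d\log R-(R'/R)\,d\tau$, whence
\begin{equation}\label{eq:da}
da=d\tau\wedge d(R'/R).
\end{equation}
Reparametrizing the family or rescaling $\ell$ changes $a$ only by a closed form.

Consider the family of all null planes through the origin of $\C^3$, given by $\alpha=(1-\tau^2,\,i(1+\tau^2),\,2\tau)$ and $c=0$. Two conjugate planes pass through each real $x\ne0$. Here $\alpha'\cdot\alpha'=4$ and $R^2=4\varrho^2$. The form $da$ is invariant under rotations and dilations. At $x=(0,0,1)$ and $\tau=0$, formula \eqref{eq:da} gives $da=-i\,dx_1\wedge dx_2$. So the two planes yield
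\begin{equation}\label{eq:mono}
da=\mp i\,\mathsf M,\qquad u=m^2/\varrho^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
The Huygens property follows from Proposition~\ref{prop:ex} and Theorem~\ref{thm:crit}. In Lorentzian signature, $\alpha'\cdot\alpha'\ne0$ unless $\alpha'$ is parallel to $\alpha$. Then $D(R'/R)=-\alpha'\cdot\alpha'/R\ne0$, whereas $D\tau=0$. So $da\ne0$ by \eqref{eq:da}.

Suppose that an operator is $M$-gauge related to $\Box$. The symbol of order $M$ of $\operatorname{ad}^M(\vartheta)$ is $(2\xi\cdot(\nabla+A))^M\vartheta$. Its vanishing means that $\vartheta(x)/U_0(x,y)$ is a polynomial in $x$. Then $W$ is rational in $x$. By \eqref{eq:W},
\[
\partial_\lambda^2\bigl(\lambda W_i(y+\lambda\xi,y)\bigr)=-\sum_jF_{ij}(y+\lambda\xi)\,\xi_j .
\]
So $\sum_jF_{ij}(x)(x_j-y_j)$ is rational in $x$ for every $y$, and therefore $F$ is rational.

Conformal maps are birational, so rationality of the field is preserved by equivalence. The field of the stated example is obtained from \eqref{eq:mono} by setting $x_3=ix_0$. It contains the factor $(x_1^2+x_2^2-x_0^2)^{-3/2}$ and is not rational.
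\end{proof}

One more lemma will be needed at the end.

\begin{lemma}\label{lem:sing}
Let $\ell_\nu(\xi)=\alpha_\nu\cdot\xi$ be finitely many pairwise non-proportional linear forms on $\C^n$, $n\ge3$. Let $N$ be a rational function with poles only on their zero sets, and let $\rho=e^N\prod\ell_\nu^{m_\nu}$ with $m_\nu\in\C$. Suppose that $\Delta^p\rho=\Delta^p(1/\rho)=0$.
\begin{enumerate}
\item[(a)] If $\alpha_\nu$ is not null, then $m_\nu=0$ and $N$ has no pole along $\ell_\nu=0$.
\item[(b)] If $\alpha_1,\alpha_2$ are null and $\alpha_1\cdot\alpha_2\ne0$, then $N$ does not have poles along both $\ell_1=0$ and $\ell_2=0$. If it has a pole along neither, then $m_1$ or $m_2$ lies in $\{0,\dots,p-1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) At a pole of $N$, the term $(\nabla N\cdot\nabla N)^p$ would be the unique most singular term of $\Delta^p\rho/\rho$. So there is no pole. The leading term of $\Delta^p\rho$ then shows that $m_\nu\in\{0,\dots,2p-1\}$. The same holds for $-m_\nu$.

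(b) By (a), we may discard the non-null forms. No other null vector is a combination of $\alpha_1$ and $\alpha_2$, apart from their multiples. So no other $\ell_\nu$ vanishes at a generic point of $\{\ell_1=\ell_2=0\}$. In suitable coordinates $\Delta=C\partial_{\ell_1}\partial_{\ell_2}+\Delta''$, where $C\ne0$ and $\Delta''$ acts on the remaining variables. The last assertion follows from the lowest term of $\Delta^p\rho$.

Suppose that $N$ has both poles. Expand it in monomials $\ell_1^j\ell_2^k$, and let $v$ be the valuation with $v(\ell_1^j\ell_2^k)=j+\varepsilon k$. For small $\varepsilon>0$, the initial form of $N$ is a single monomial with $j<0$. If it has $k=0$, increase $\varepsilon$ until a monomial with $k<0$ first joins it. In either case $v(N)<0$, and the initial form depends on both $\ell_1$ and $\ell_2$. Then $(C\,\partial_{\ell_1}N\,\partial_{\ell_2}N)^p$ has valuation $p(2v(N)-1-\varepsilon)$. Every other term of $\Delta^p\rho/\rho$ has larger valuation, a contradiction.
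\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $L=\sum_j(\partial_j+A_j)^2-u$. The operators $L$ and $L-\partial_0^2$ have the same Hadamard coefficients, which do not depend on time. By Theorem~\ref{thm:crit}, the Huygens property means that $n=2p+1\ge3$ and $U_p\equiv0$. By \eqref{eq:transport}, the latter is equivalent to
\begin{equation}\label{eq:term}
U_k\equiv0\quad\text{for all }k\ge p .
\end{equation}

If (2) holds, then \eqref{eq:term} follows from Proposition~\ref{prop:ex} and \eqref{eq:mono}, because the series $\sum U_kt^k$ is multiplicative over orthogonal groups of variables.

Assume now \eqref{eq:term}. We show in turn that $F$ and $u$ are algebraic, that the singularities of $F$ are mild and of a special shape, and that only monopoles have such singularities.

\subsection{Separating the variables}

We may assume that $0\in\Omega$. Let $\cF$ be the field of meromorphic germs in $(x,\xi)$ at $(0,e_n)$. Put $r=x_n/\xi_n$ and $z=x-r\xi$. In the coordinates $(z,\xi,r)$, the derivation $X=\xi\cdot\nabla_x$ is $\partial/\partial r$.

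Let $\cC=\ker X$ be the field of germs in $(z,\xi)$. Let $\cB=\cC(r)$, and let $\cB'$ be the algebraic closure of $\cB$ in $\cF$. The fields $\cB$ and $\cB'$ are stable under conjugation and under $\partial_{x_i}$ and $\partial_{\xi_i}$. These derivatives always refer to the coordinates $(x,\xi)$.

Define $\psi_j(x,\xi)$ by
\[
(X+A\cdot\xi)\psi_j=L\psi_{j-1},\qquad \psi_{-1}=0,\qquad \psi_j|_{x_n=0}=\delta_{j0}.
\]
Then $\psi_j$ is homogeneous of degree $-j$ in $\xi$. Write $g=\psi_0$. Since $A$ is imaginary, $\bar g=1/g$. The next formula has a one-dimensional counterpart in \cite{Ili}.

\begin{claim}
There are analytic functions $c_l(y,\xi)$, homogeneous of degree $-l$ in $\xi$, with $c_0=1/g$, such that for $x-y$ in a cone around $e_n$,
\[
U_k(x,y)=\sum_{i+j+l=k}\frac{(-1)^i}{i!}\,\Delta_\xi^i\bigl[c_l(y,\xi)\psi_j(x,\xi)\bigr]\Big|_{\xi=x-y}.
\]

To see this, call the right-hand side $Z_k$ and write $\nabla^A=\nabla_x+A$. The $i$-th term has degree $-k-i$ in $\xi$, and $[\Delta_\xi^i,\xi\cdot\nabla^A]=2i\,\nabla^A\cdot\nabla_\xi\,\Delta_\xi^{i-1}$. Hence, before substituting $\xi=x-y$,
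\[
(k+\xi\cdot\nabla^A+\xi\cdot\nabla_\xi)Z_k=(L+2\nabla^A\cdot\nabla_\xi+\Delta_\xi)Z_{k-1}.
\]
So the $Z_k$ satisfy the recursion in \eqref{eq:transport} for any choice of the $c_l$. Suppose that $c_0,\dots,c_{k-1}$ have been found, and provisionally put $c_k=0$. Then $U_k-Z_k$ solves the homogeneous equation. It is therefore $g(x,x-y)$ times a function of $(y,x-y)$ of degree $-k$ in $x-y$. Take this function as $c_k$.\hfill$\square$
\end{claim}

Put $y=z+r_1\xi$ and $x=z+r_2\xi$, and write $v\otimes w$ for $v(y,\xi)w(x,\xi)$. By homogeneity,
\begin{equation}\label{eq:sep}
(r_2-r_1)^{2k}U_k=\sum_{i+j+l=k}\frac{(-1)^i}{i!}(r_2-r_1)^{j+l}\,\Delta_\xi^i(c_l\otimes\psi_j),
\end{equation}
where the derivatives are expanded by the Leibniz rule. This function is separable in $(r_1,r_2)$.

If a finite sum $\sum v_s\otimes w_s$ vanishes as a function, it vanishes in $\cF\otimes_\cC\cF$. Indeed, we may take the $v_s$ independent over $\cC$ and compare Taylor coefficients in $r_2$. So for $k\ge p$ the right-hand side of \eqref{eq:sep} is the zero tensor. Passing to $\cF\otimes_\cB\cF$ kills $r_2-r_1$ and leaves
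\begin{equation}\label{eq:key}
\Delta_\xi^k(\bar g\otimes g)=0\quad\text{in }\cF\otimes_\cB\cF,\qquad k\ge p .
\end{equation}

\begin{claim}\label{cl:finite}
The derivatives $\partial_\xi^\beta g$ span a finite-dimensional space over $\cB$.

Let $\phi:\cF\to\cB$ be a $\cB$-linear map that kills $\partial^\beta_\xi g$ for $|\beta|<p$. It is enough to show that the formal series $\eta(\lambda)=\sum\phi(\partial_\xi^\beta g)\lambda^\beta/\beta!$ is zero. Put $\bar\phi(v)=\overline{\phi(\bar v)}$. Applying $\bar\phi\otimes\phi$ to \eqref{eq:key} gives $\Delta^k(\bar\eta\eta)(0)=0$ for $k\ge p$.

If $\eta\ne0$, its lowest form $\eta_k$ has degree $k\ge p$, so $\Delta^k(\bar\eta_k\eta_k)=0$. Evaluate its coefficients at a generic real point. We obtain a non-zero, non-negative form of degree $2k$ with zero mean on the sphere, which is impossible.\hfill$\square$
\end{claim}

Put $f=\log g$ and $f_i=\partial_{\xi_i}f$. The next step is a case of a theorem of Harris and Sibuya \cite{HS}.

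\begin{claim}
Each $f_i$ lies in $\cB'$.

Otherwise, extend the degree valuation of $\cB(f_i)$ to a valuation $v$ on $\cF$. It is trivial on $\cB$, and $v(f_i)<0$. The series
\[
\Gamma_\pm(s)=\sum_k\frac{\partial_{\xi_i}^k(g^{\pm1})}{g^{\pm1}}\,\frac{s^k}{k!}
\]
satisfy $\Gamma_+\Gamma_-=1$. By Claim~\ref{cl:finite} and its conjugate, their coefficients have only finitely many valuations. Let $\mu_\pm$ be the least ones, first attained at the indices $k_\pm$. Then $\mu_+<0$ and $\mu_-\le0$. The coefficient of $s^{k_++k_-}$ in $\Gamma_+\Gamma_-$ has valuation $\mu_++\mu_-<0$, a contradiction.\hfill$\square$
\end{claim}

Differentiating $Xf=-A\cdot\xi$ gives
\begin{equation}\label{eq:f}
w_i:=\partial_{x_i}f+A_i=-Xf_i,\qquad X^2f_i=\sum_jF_{ij}\xi_j,\qquad X\partial_{\xi_j}f_i+\partial_{x_i}f_j+\partial_{x_j}f_i=0 .
\end{equation}
In particular, $F_{ij}=\partial_{x_i}w_j-\partial_{x_j}w_i$ lies in $\cB'$.

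\begin{claim}
The potential $u$ lies in $\cB'$.

Let $\cN=\cF/\cB'$, and denote classes by brackets. Put $\zeta=\psi_1/g$ and $\zeta^*=c_1g$. We have $X\zeta=\operatorname{div}w+w\cdot w-u$, so $X[\zeta]=-[u]$. Since $w$ is imaginary, $X(\zeta-\bar\zeta)=-2X\sum\partial_{x_i}f_i$, so $[\bar\zeta]=[\zeta]$.

Divide \eqref{eq:sep} by $U_0=\bar g\otimes g$. This replaces $c_l\otimes\psi_j$ by $c_lg\otimes\psi_j/g$, and $\partial_{\xi_i}$ by $\partial_{\xi_i}+1\otimes f_i-f_i\otimes1$. For $k=1$, the derivative in $r_2$ at $r_2=r_1$ gives $[\zeta^*]=-[\zeta]$. For $k\ge p+2$, apply the ring homomorphism
\[
\cF\otimes_\cC\cF\to(\cF\otimes_{\cB'}\cF)[[h]],\qquad v\otimes v'\mapsto\sum_m\frac{h^m}{m!}\,v\otimes X^mv' .
\]
It sends $r_2-r_1$ to $h$. For $b\in\cB'$, it sends $1\otimes b-b\otimes1$ into $h\cB'[[h]]$. Now project to $\cN\otimes_{\cB'}\cN$. The terms with $j=0$ or $l=0$ disappear, and the coefficient of $h^2$ gives
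\begin{equation}\label{eq:key2}
\Delta_\xi^k([\bar\zeta]\otimes[\zeta])=0,\qquad k\ge p .
\end{equation}
As in Claim~\ref{cl:finite}, the classes $\partial_\xi^\beta[\zeta]$ span a finite-dimensional $\cB'$-space $V$.

We show that the span of all $\partial_x^\beta V$ is finite-dimensional too. Filter it by $|\beta|$. The associated graded space is a module over a polynomial ring, generated by $V$. If it is infinite-dimensional, its support contains a point $\gamma\ne0$ with coordinates in an algebraic closure $\mathbb K$ of $\cB'$. A non-zero functional on the fibre at $\gamma$ restricts to a non-zero $\phi:V\to\mathbb K$. Form the series $\eta$ as before, with $[\zeta]$ in place of $g$.

The relations $\partial_\xi^\beta X[\zeta]=0$ for $\beta\ne0$ say that $\bigl(\gamma\cdot(\xi+\lambda)\bigr)\eta(\lambda)$ is constant. So $\gamma\cdot\xi\ne0$, and after rescaling $\eta=1/(1+\gamma\cdot\lambda)$. The real elements of $\cB'$ form a formally real field. Using a real closure, we extend conjugation to $\mathbb K$ so that $\gamma\cdot\bar\gamma\ne0$. By \eqref{eq:key2} and its $\xi$-derivatives, $\Delta^p(\bar\eta\eta)=0$. This is false. If $\gamma\cdot\gamma\ne0$, each Laplacian raises the order of the pole by two. If $\gamma\cdot\gamma=0$, then $\Delta^p(\bar\eta\eta)=(p!)^2(2\gamma\cdot\bar\gamma)^p(\bar\eta\eta)^{p+1}$.

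Thus the derivatives of $u$ span a finite-dimensional $\cB'$-space. Filter the $\cB'$-algebra that they generate by polynomial degree. Since $U_p(x,x)=0$, the class of $u$ in the associated graded algebra is nilpotent. In characteristic zero, derivations preserve the nilradical, so the classes of all derivatives of $u$ are nilpotent. Finitely many of them generate the graded algebra. The algebra is therefore finite-dimensional, and $u\in\cB'$.\hfill$\square$
\end{claim}

So $F$ and $u$ are algebraic along an open set of lines. By (A), applied to $n$ independent directions, they are algebraic over $\C(x)$. Let $S\subset\PP^n$ be a reduced real hypersurface that contains the hyperplane at infinity and the singularities of all their branches. We move the origin off $S$ and repeat the construction there.

\subsection{Bounding the singularities}

As in \cite{YZ}, high powers of the Laplacian will isolate an eikonal term.

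\begin{claim}\label{cl:bounded}
Let $(y,\xi)$ be a generic real point near $(0,e_n)$. Every analytic continuation of $f_i$ along the line $x=y+\lambda\xi$ is bounded near finite points and is $O(|\lambda|)$ at infinity.

By \eqref{eq:W} and \eqref{eq:f}, $\lambda W_i+f_i$ is affine in $\lambda$. So it suffices to show that $W$ stays bounded when $x$, after following any path in the line, tends to a point $x_*\in S$.

Let $\varphi$ be a local equation of $S$ at $x_*$. The functions $W$ and $u_j=U_j/U_0$ are built from $F$ and $u$ by products, derivatives and integration along lines through $y$. These lines are transversal to $S$. Hence, for $x$ near $x_*$, they are finite sums of terms $\varphi^c(\log\varphi)^kh(x,y)$, with $c\in\mathbb Q$ and $h$ holomorphic.

Each non-zero function of this kind has a leading monomial in $\varphi$ and $\log\varphi$, whose coefficient is holomorphic in $(x_*,y)$. After a small real change of $(y,\xi)$, these finitely many coefficients are non-zero at our point. Derivatives in $y$ act only on coefficients. So, as $x\to x_*$ along a ray,
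\begin{equation}\label{eq:tame}
\partial_y^\beta u_j=O(|u_j|),\qquad \partial_y^\beta W=O(|W|).
\end{equation}

Suppose that $W$ is unbounded. It is algebraic on the line, so its leading monomial is a negative power of $\varphi$. We can therefore choose a ray on which $\lambda$ is not real and $Z=2\operatorname{Re}W$ satisfies $|Z|\asymp|W|\to\infty$.

Use Lemma~\ref{lem:comp} with $x'=y+\lambda'\xi$ and $\theta=\lambda/(\lambda-\lambda')$, and divide by $U_0(x,y)U_0(y,x')$. Continue the identity along our path in $\lambda$ and along the conjugate path in $\lambda'$. Then $1-\theta=\bar\theta$, and for $k\ge2p$ we get
\[
\sum_{j,l<p}\frac{\bar\theta^{-j}\theta^{-l}}{(k-j-l)!}\,\bigl((\nabla_y+Z)^2\bigr)^{k-j-l}(u_j\bar u_l)=0 .
\]
Put $b_j=u_j/(\bar\theta|Z|^2)^j$, so that $b_0=1$. By \eqref{eq:tame},
\[
\sum_{j,l<p}\frac{b_j\bar b_l\,(1+o(1))}{(k-j-l)!}=0 .
\]
Let $(b_j^*)$ be a limit point of the normalized vectors $(b_j)$. Then the Taylor coefficients of $e^s\bigl|\sum b^*_js^j\bigr|^2$, $s\in\R$, vanish from order $2p$ on. This is impossible.\hfill$\square$
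\end{claim}

Let $K\subset\cF$ be the field generated over $\C(x)$ by all branches of the $F_{ij}$, and let $G$ be its Galois group. By (B), continuation along a generic line realizes all of $G$. Hence $K\cap\cB=\C(x)$, and $G$ is also the Galois group of $\cB K$ over $\cB$.

The element $f_i$ differs from its normalized trace over $\cB K$ by an element of $\ker X^2=\cC+r\cC$. So $f_i\in\cB K$. Its average $\hat f_i$ over $G$ is rational in $r$, and by Claim~\ref{cl:bounded} it is affine in $r$. Thus $\omega_i=f_i-\hat f_i$ has average zero and satisfies
\begin{equation}\label{eq:omega}
X^2\omega_i=\sum_jF_{ij}\xi_j .
\end{equation}

It is the only such element of $\cB K$. In a basis of $K$, its coordinates are therefore the unique solution in $\cC(r)$ of a linear differential system defined over $\C(z,\xi)(r)$. Uniqueness persists over the algebraic closure of $\cC$. So the solution is fixed by all automorphisms over $\C(z,\xi)$, which means that $\omega_i\in K(\xi)$.

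Put $\omega=\sum\omega_i\,d\xi_i$. For fixed $x$ it is a closed rational $1$-form, invariant under dilations. Divide \eqref{eq:key} by $\bar g\otimes g$ and apply $v\otimes v'\mapsto\sigma'(v)\sigma(v')$, where $\sigma,\sigma'\in G$. This gives
\begin{equation}\label{eq:rho}
\Delta_\xi^p\rho_{\sigma\sigma'}=0,\qquad\text{where }\rho_{\sigma\sigma'}=\exp\int(\sigma\omega-\sigma'\omega).
\end{equation}

The next argument is an analogue for branch points of the zero-residue argument of \cite{BV98}.

\begin{claim}\label{cl:rank}
Let $\Sigma$ be a non-linear component of the branch hypersurface of $K$. Then the tangent hyperplanes of $\Sigma$ form a curve in the dual space.

Near a generic point, choose affine coordinates $(x_1,x')$ in which $\Sigma$ is given by $\varphi=x_1-Q(x')-O(|x'|^3)=0$. Here $Q\ne0$ is a quadratic form. Some branch of $F$ is ramified along $\Sigma$. Let $\tilde F\ne0$ be the part of its Puiseux expansion with exponents in one non-zero class modulo $\mathbb Z$. It is a linear combination of branches, so it is closed. Termwise integration in $\varphi$ gives
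\[
\tilde F=d\tilde A,\qquad \tilde A=\varphi^c\,e(x)\cdot dx',
\]
with $c\notin\mathbb Z$, $e$ holomorphic and $e(0)\ne0$. On a generic line, a second primitive of $\tilde F(\cdot,\xi)$ contains the power $\varphi^{c+1}$. So $c>-1$ by Claim~\ref{cl:bounded}.

For $Q(\xi')\ne0$ and small $\delta$, the line $x=(\delta,r\xi')$ meets $\Sigma$ at two nearby points. The integral of $\tilde A$ between them is
\[
I=\delta^{c+1/2}\Bigl(\frac{e(0)\cdot\xi'}{\sqrt{Q(\xi')}}\int_{-1}^1(1-s^2)^c\,ds+o(1)\Bigr).
\]
It is a constant multiple of the integral over a figure-eight loop, on which all branches of $F$ are single-valued. When the line moves with velocity $\dot x$, which is affine in $r$, the loop integral has derivative $\oint\tilde F(\dot x,\xi)\,dr$. This vanishes by \eqref{eq:omega} and two integrations by parts.

So $I$ is constant. Hence $c=-1/2$, and $Q$ is proportional to $(e(0)\cdot\xi')^2$. The Gauss map of $\Sigma$ therefore has rank one.\hfill$\square$
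\end{claim}

For a hyperplane $H$, let $\ell_H(\xi)=\alpha_H\cdot\xi$ be the linear part of its equation.

\begin{claim}\label{cl:curve}
There is a curve $\Gamma$ in the dual space, possibly reducible or empty, with the following property. For generic $x$, the poles of every $\sigma\omega$ lie on the sets $\ell_H=0$, where $H\in\Gamma$ passes through $x$.

Expand $\omega$ in a basis of $K$ over $\C(x)$. Let $T(x,\xi)$ be an irreducible factor of the denominators that involves $\xi$, and let $m\ge1$ be the order of the pole. By \eqref{eq:omega}, $T$ divides $XT$, since otherwise $X^2$ would raise this order. Comparing degrees in $x$ gives $XT=0$. So $T=0$ is a hypersurface in the space of lines.

On a generic line of this hypersurface, the conjugates of $T^m\omega$ are affine in $r$, are not all zero, and sum to zero. So the monodromy along that line is a proper subgroup of $G$. By (B), the line is not transversal to the branch hypersurface. There are two cases.

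If these lines are tangent to a non-linear component, Claim~\ref{cl:rank} applies. Otherwise, they are the lines meeting an irreducible variety $Y\subset\PP^n$ of codimension two. For generic $y\in Y$, the generic line through $y$ then has reducible preimage in the cover defined by $K$. So the field of rational functions constant on these lines is not algebraically closed in $K$. Together with $\C(x)$, its algebraic closure in $K$ generates a field $K_y\ne\C(x)$ whose branch hypersurface is a cone with vertex $y$.

There are only finitely many intermediate fields, so $K_y$ is the same for a Zariski dense set of $y\in Y$. The vertices of its branch hypersurface form a linear space containing $Y$. This space is not a hyperplane, because the complement of a hyperplane is simply connected. So $Y$ is linear, and our lines lie in the hyperplanes of a pencil.\hfill$\square$
\end{claim}

\subsection{Identifying the monopoles}

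Fix a generic real $x$. By Claim~\ref{cl:curve},
\[
\sigma\omega=dN_\sigma+\sum_Hm_\sigma(H)\frac{d\ell_H}{\ell_H},
\]
where $N_\sigma$ is rational of degree zero in $\xi$. By \eqref{eq:rho}, Lemma~\ref{lem:sing} applies to every difference $\sigma\omega-\sigma'\omega$. The forms $\sigma\omega$ sum to zero, so by part (a) only null hyperplanes occur. For these, $\alpha_H\cdot\bar\alpha_H\ne0$. Since $f$ is imaginary, the set of forms $\sigma\omega$ is invariant under $\sigma\omega\mapsto-\overline{\sigma\omega}$.

Write $\sigma\sim_H\sigma'$ if $N_\sigma-N_{\sigma'}$ has no pole along $\ell_H=0$. By part (b), any two elements of $G$ are related by $\sim_H$ or by $\sim_{\bar H}$. Hence one of these equivalence relations has a single class, and by conjugation both do. So the differences $N_\sigma-N_{\sigma'}$ have no poles, and $dN_\sigma=0$.

The residues of $\sigma\omega+\overline{\sigma\omega}$ at $H$ and $\bar H$ are conjugate numbers. Part (b), applied to this form and to its negative, shows that they vanish. Thus
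\begin{equation}\label{eq:real}
\overline{\sigma\omega}=-\sigma\omega\qquad\text{for all }\sigma\in G .
\end{equation}

Now let $x$ vary, and write $\omega=d_\xi\tilde f$ with $\tilde f=\sum_Hm(H)\log\ell_H$. The last identity in \eqref{eq:f} passes to $\omega$, and it says that $X\tilde f$ is affine in $\xi$. The logarithmic terms of $X\tilde f$ must vanish, so the numbers $m(H)$ do not depend on $x$. Moreover, $X\log\ell_H=-a_H\cdot\xi$, where $a_H$ is the $1$-form associated with the corresponding branch of $\Gamma$. The computation that gave \eqref{eq:f}, compared with \eqref{eq:omega}, yields
\begin{equation}\label{eq:F}
F=\sum_Hm(H)\,da_H .
\end{equation}

Discard the components of $\Gamma$ on which $m$ vanishes. By (C), continuation in $x$ permutes the hyperplanes of each component arbitrarily and independently. As $\omega$ has average zero, the residues on each component sum to zero. In particular, they are not all equal.

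If $H$ and $H'$ lie on one component and $m(H)\ne m(H')$, their transposition changes $\omega$ by a form with poles exactly at $H$ and $H'$. By \eqref{eq:real}, $H'=\bar H$. On a component of degree at least three, some $H$ would have two such partners. So every component $\Gamma_j$ is a real conic, with residues $q_j/2$ at $H_j$ and $-q_j/2$ at $\bar H_j$.

The plane of $\Gamma_j$ is a real three-dimensional space of affine functions. It contains no non-zero constant, for otherwise the linear parts would fill a real two-dimensional space of null vectors. So it consists of the functions $\alpha\cdot(x-x_*)$, where $x_*$ is real and $\alpha$ runs through a real three-dimensional space $E_j$. The conic $\Gamma_j$ is the family of all null ones in its complexification. By \eqref{eq:mono} and \eqref{eq:F}, $B=\sum\pm q_j\mathsf M_j$.

Interchanging $H_j$ and $\bar H_j$ for all $j$ at once, we get from \eqref{eq:rho}
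\[
\Delta^p\rho=0,\qquad \rho=\prod_j\bigl(\ell_{H_j}/\ell_{\bar H_j}\bigr)^{q_j}.
\]
By Lemma~\ref{lem:sing}(b), each $q_j$ is an integer, and we may label $H_j$ so that $q_j>0$. By the same lemma, the normals of $\bar H_j$ and $\bar H_k$ are orthogonal for $j\ne k$. The parameters of these two hyperplanes are independent functions of $x$, because their gradients are non-zero multiples of the two distinct normals. So the orthogonality holds on all of $\Gamma_j\times\Gamma_k$, and $E_j\perp E_k$.

Finally, $\Delta^k(\ell_{H_j}/\ell_{\bar H_j})^{q_j}$ is non-zero exactly when $k\le q_j$. The factors of $\rho$ depend on orthogonal groups of variables, so $\Delta^{\sum q_j}\rho\ne0$. Therefore $\sum q_j\le p-1=(n-3)/2$. By analyticity, the formula for $B$ holds throughout $\Omega$.
\end{proof}

\begin{remark}
The relation $n=2p+1$ entered only through Hadamard's criterion. So the proof also characterizes, in every dimension, the analytic magnetic fields for which some Schr\"odinger operator has a finite heat kernel expansion. For the field $\sum q_j\mathsf M_j$, the least possible degree of the polynomial $\sum_kU_kt^k$ is $\sum|q_j|$.
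\end{remark}

\end{document}
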